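# Products of conjugates in quaternion algebras over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a quaternion division algebra over a number field, and let $g\ne\pm1$ be an element of its group $D^1$ of elements of reduced norm one. We show that the number of conjugates of $g^{\pm1}$ needed to express an element of $D^1$ is determined by the ramified completions of $D$, up to an additive error of at most $180$. It follows that every conjugacy class and every word has finite width in $D^1$, and that every conjugacy class has finite width in $\mathrm{SO}_3(\mathbf Q)$. The proof rests on a Hasse principle for the intersection of a product of two conjugacy classes with a coset of a torus, which we deduce from the arithmetic of Châtelet surfaces.

## 1. Introduction

In $\mathrm{SL}_2$ over a number field, every element is a product of a bounded number of conjugates of a given non-central element. The anisotropic forms of $\mathrm{SL}_2$ are harder to handle, because they have no unipotent elements to calculate with. The subgroup generated by a conjugacy class in such a group has been known since 1980. In this paper we determine, up to an absolute constant, how many factors are needed.

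Suppose $D$ is a quaternion division algebra over a number field $K$. Let $G=\mathrm{SL}_1(D)$, so that $G(K)=D^1$. Let $\Sigma$ be the set of places, finite or real, at which $D$ ramifies. We view $G(K)$ as a dense subgroup of the compact group
$$G_\Sigma=\prod_{v\in\Sigma}G(K_v).$$

**(1.1) Theorem.** *Let $g$ and $z$ be elements of $G(K)$ with $g\neq\pm1$. If $z$ is a product of $n$ conjugates of $g^{\pm1}$ in $G_\Sigma$, then $z$ is a product of at most $n+180$ conjugates of $g^{\pm1}$ in $G(K)$.*

If $X$ is a subset of a group, we write $X^{[n]}$ for the set of products of at most $n$ elements of $X\cup X^{-1}$. The *width* of $X$ is the least $n$ for which $X^{[n]}$ is the whole subgroup generated by $X$. The width of a group word is the width of its set of values. In these terms we have the following finiteness result.

**(1.2) Theorem.** *Every conjugacy class and every word has finite width in $G(K)$, and every bi-invariant metric on $G(K)$ is bounded. Every conjugacy class has finite width in $D^*/K^*$.*

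The groups $D^*/K^*$ are exactly the special orthogonal groups of the anisotropic ternary quadratic forms over $K$. In particular, the last statement applies to $\mathrm{SO}_3(\mathbf Q)$.

Both theorems come from a statement about elements near the identity.

**(1.3) Theorem.** *Let $C$ be the conjugacy class in $G(K)$ of an element $g\ne\pm1$. There is an open neighborhood $U$ of $1$ in $G_\Sigma$ such that $G(K)\cap U\subset C^{[180]}$. If $g$ has infinite order, then $180$ may be replaced by $90$.*

The proof uses the torus $T$ that centralizes $g$. In §3 we show that membership of a general element in a product of two classes that meet $T(K)$ can be tested locally. In §4 we prove the same for the question of whether such a product meets a coset of $T(K)$, and we deduce that ten conjugates suffice to reach every coset near the identity. In §5 we show that eighty more suffice to reach the elements of $T(K)$ near the identity. In §6 we derive Theorems 1.1 and 1.2 and give explicit bounds when $G(K)/\{\pm1\}$ is simple.

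The normal subgroups of orthogonal groups over number fields were studied by Kneser [5], whose method works for forms in at least five variables. For three variables he made a conjecture, which was settled in two stages. Platonov and Rapinchuk [9] computed the commutator subgroup of $G(K)$. Margulis [7] then showed that every non-central normal subgroup of $G(K)$ is open in the topology induced from $G_\Sigma$; see also [10, Ch. 9]. The analogue for all simply connected almost simple groups is the Margulis–Platonov conjecture, a proof of which is announced in [8].

These statements do not bound the length of a product. In the appendix to [1], Avni and Meiri obtain such bounds for spinor groups in the range where Kneser's method applies. For quaternion algebras, Margulis's argument begins with his finiteness theorem [6], which is proved by ergodic theory and supplies no bound. We do not use [6], [7], or [9], so Theorem 1.3 also gives a new proof of Margulis's description of the normal subgroups. We do follow Kneser in first proving transitivity on a sphere, here $G/T$, and then treating the stabilizer. Our main Diophantine tool is the theorem of Colliot-Thélène, Sansuc, and Swinnerton-Dyer [4] on Châtelet surfaces. We have not tried to make the constants small.

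*Convention.* Conjugacy classes in $G(F)$ are always taken under $G(F)$, and not under the full multiplicative group of the algebra.

## 2. Preliminaries

Suppose $A$ is a quaternion algebra over a field $F$ of characteristic zero and $L$ is an étale quadratic subalgebra. We write $A^1$ for the elements of reduced norm one, $\lambda\mapsto\bar\lambda$ for the involution of $L$, and $N$ for the norm from $L$ to $F$. By a *norm* we mean an element of $N(L^*)$.

We have $A=L\oplus Lj$, where $j\lambda=\bar\lambda j$ for $\lambda\in L$ and $j^2=\beta\in F^*$. For $x\in A$ we write $x=p(x)+q(x)j$. For $p,q\in L$ and $\lambda\in L^*$ we have
$$\operatorname{Nrd}(p+qj)=N(p)-\beta N(q),\qquad \lambda(p+qj)\lambda^{-1}=p+(\lambda/\bar\lambda)\,qj. \tag{1}$$
If $g\in L$ and $h=p+qj\in A^1$, then $h^{-1}=\bar p-qj$, and multiplying out gives
$$hgh^{-1}=sg+(1-s)\bar g+pq(\bar g-g)j,\qquad\text{where } s=N(p). \tag{2}$$

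We will use two simple observations. First, the $A^1$-conjugacy class of an element $g\in L$ is stable under conjugation by $L^*$. Indeed, conjugating $hgh^{-1}$ by $\lambda$ amounts to replacing $h$ by $\lambda h\lambda^{-1}$.

Second, if $F$ is a local field and $A$ is split, then $N(p(h))$ is unbounded on $A^1$. To see this, write $\beta=N(\gamma)$ and take
$$h=\tfrac12(c+c^{-1})+\tfrac12(c-c^{-1})\gamma^{-1}j\qquad\text{with } c\in F^* \text{ large.}$$

The group $G$ satisfies weak approximation. It also satisfies strong approximation: for every place $v_0\notin\Sigma$, the group $G(K)$ is dense in the restricted product of the $G(K_v)$ with $v\ne v_0$ [10, Ch. 7]. We will also use the Hasse norm theorem for quadratic extensions, and the Hasse principle and weak approximation for smooth quadrics.

The remaining tool concerns a pair of norm equations. Such pairs were first studied by Colliot-Thélène, Coray, and Sansuc [3].

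**(2.1) Lemma.** *Let $L=K(\sqrt a)$ be a quadratic field extension, and let $P_1,P_2\in K[u]$ be coprime irreducible quadratic polynomials. Suppose that for every place $v$ there is a $u_v\in K_v$ such that $P_1(u_v)$ and $P_2(u_v)$ lie in $N(L_v^*)$. Then there is a $u\in K$, as close as we like to $u_v$ at any finite set of places, such that $P_1(u)$ and $P_2(u)$ lie in $N(L^*)$.*

*Proof.* Let $X$ be a smooth projective compactification of the surface
$$y_1^2-ay_2^2=P_1(u)P_2(u).$$
The Brauer group of $X$ is generated by $\operatorname{Br}K$ and the class $\mathcal A=(a,P_1(u))$; see [11, §7.1]. By [4, Thm. 8.11], the set $X(K)$ is dense in the set of adelic points of $X$ that are orthogonal to $\operatorname{Br}X$.

The $u_v$ lift to an adelic point at which $\mathcal A$ vanishes at every place, so this point can be approximated by rational points. Since $X$ is projective, $\mathcal A$ vanishes on all of $X(K_v)$ for $v$ outside a finite non-empty set $S$. We may assume that $S$ contains the given places.

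At a rational point that is close enough at the places of $S$, the product $P_1(u)P_2(u)$ is a norm and $\mathcal A$ vanishes at every place. By the Hasse norm theorem $P_1(u)$ is a norm, and therefore so is $P_2(u)$. $\square$

## 3. Products of two classes

Let $F$, $A$, and $L$ be as in §2. Let $g_1$ and $g_2$ be elements of $L$ of norm one, different from $\pm1$, and let $C_1$ and $C_2$ be their classes in $A^1$. Put
$$t_+=\operatorname{Trd}(g_1g_2),\qquad t_-=\operatorname{Trd}(g_1\bar g_2),$$
and note that $t_+-t_-=(g_1-\bar g_1)(g_2-\bar g_2)\neq0$.

We call an element $x\in A^1$ *general* if $\operatorname{Trd}x\notin\{2,-2,t_+,t_-\}$, and we let $\Omega$ denote the set of general elements of $C_1C_2$. A *model* for $x$ is an element $y=g_1hg_2h^{-1}$, with $h\in A^1$, such that $\operatorname{Trd}y=\operatorname{Trd}x$. Finally, we put
$$s(x)=\frac{\operatorname{Trd}x-t_-}{t_+-t_-}.$$

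**(3.1) Lemma.** *Suppose $x\in A^1$ is general.*

(a) *The element $x$ has a model if and only if $s(x)$ and $(s(x)-1)/\beta$ are norms.*

(b) *If $y$ is a model for $x$, then $x=dyd^{-1}$ for some $d\in A^*$. For any such $d$, we have $x\in\Omega$ if and only if $\operatorname{Nrd}d\in N(L^*)\cdot\operatorname{Nrd}(F[y]^*)$.*

*Proof.* By (2), for $h=p+qj\in A^1$ we have
$$\operatorname{Trd}(g_1hg_2h^{-1})=N(p)\,t_++(1-N(p))\,t_-. \tag{3}$$
So the models for $x$ come from the pairs $(p,q)$ with $N(p)=s(x)$ and $\beta N(q)=s(x)-1$. This proves (a).

Formula (2) also shows that two models have the same component in $L$, and that their components in $Lj$ differ by a factor of norm one. By Hilbert's Theorem 90 and (1), the models form a single orbit under conjugation by $L^*$.

The elements $x$ and $y$ have the same separable characteristic polynomial. So they are conjugate under $A^*$, and the centralizer of $y$ in $A^*$ is $F[y]^*$. Now $x$ lies in $C_1C_2$ exactly when it is conjugate under $A^1$ to some model, that is, exactly when $d\in A^1\cdot L^*\cdot F[y]^*$. This is the condition in (b). $\square$

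**(3.2) Lemma.** *Suppose $F$ is a local field.*

(a) *The set $\Omega$ is open in $A^1$.*

(b) *If $L\cong F\times F$, then $\Omega$ consists of all general elements.*

(c) *If $A$ is split and $g\in L$ has norm one and is not $\pm1$, then the elements*
$$b(h_1,h_2,h_3,h_4)=h_1gh_1^{-1}\cdot h_2g^{-1}h_2^{-1}\cdot h_3gh_3^{-1}\cdot h_4g^{-1}h_4^{-1}\qquad(h_k\in A^1)$$
*are dense in $A^1$.*

*Proof.* Consider the map $(e,h)\mapsto e\,g_1hg_2h^{-1}e^{-1}$ from $A^1\times A^1$ to $A^1$, at a point whose image is general. Varying $e$ gives the tangent plane to the level surface of the trace. The components $p$ and $q$ of $h$ are invertible, so we can rescale them by elements of $F$ near $1$ while keeping $\operatorname{Nrd}h=1$. By (3), the trace has non-zero derivative in this direction. Thus the map is a submersion at the point, which proves (a).

If $L$ is split then every element of $F^*$ is a norm, so (b) follows from Lemma 3.1.

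For (c), apply (3) to $g$ and $g^{-1}$. Since $N(p(h))$ is unbounded, we can choose $h$ so that $e=ghg^{-1}h^{-1}$ has very large trace. Then $(\operatorname{Trd}e)^2-4$ is a non-zero square, so $F[e]\cong F\times F$. Now apply (b) to this subalgebra, with $g_1=g_2=e$. It shows that the products of two conjugates of $e$ are dense, and each such product has the required form. $\square$

We return to the division algebra $D$, with $L$ a quadratic subfield. We write $\Omega$ for the subset of $G(K)$ defined above and $\Omega_v$ for the corresponding subset of $G(K_v)$.

**(3.3) Proposition.** *If $x\in G(K)$ lies in $\Omega_v$ for every place $v$, then $x\in\Omega$.*

*Proof.* By Lemma 3.1(a) and the Hasse norm theorem, $x$ has a model $y$ over $K$. Write $x=dyd^{-1}$ with $d\in D^*$. Lemma 3.1(b) shows that the quadratic form
$$(\lambda,\mu)\longmapsto N(\lambda)-\operatorname{Nrd}(d)\operatorname{Nrd}(\mu)$$
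on $L\oplus K[y]$ is isotropic at every place. Hence it has a non-trivial zero over $K$. Since $L$ and $K[y]$ are fields, both components of this zero are non-zero. So $\operatorname{Nrd}d=N(\lambda)\operatorname{Nrd}(\mu^{-1})$, and Lemma 3.1(b) gives $x\in\Omega$. $\square$

## 4. Cosets of the torus

Fix an element $g\in G(K)$ of infinite order, with conjugacy class $C$. Let $L=K(g)$, write $L=K(i)$ with $i^2=a\in K$, and let $T$ be the torus of elements of $L$ of norm one. We apply §3 with
$$g_1=g,\qquad g_2=g^2.$$
Then $\Omega\subset C^{[3]}$. Because $g$ has infinite order, neither $t_+=\operatorname{Trd}g^3$ nor $t_-=\operatorname{Trd}g$ is equal to $0$ or $\pm2$.

We call a place of $K$ *split* if it splits in $L$. We call a finite place *good* if it is inert in $L$, its residue field has more than $7$ elements, and the numbers
$$2,\quad \beta,\quad t_+,\quad t_-,\quad t_+-t_-,\quad t_+^2-4,\quad t_-^2-4$$
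are all units there. All but finitely many places are split or good.

At a good place $v$, let $R_v$ and $R'_v$ be the valuation rings of $K_v$ and $L_v$, and let $\mathcal O_v=R'_v\oplus R'_vj$. Then $\mathcal O_v\cong M_2(R_v)$, the group $T(K_v)$ lies in $\mathcal O_v$, and every unit of $R_v$ is a norm.

**(4.1) Lemma.** *Suppose $v$ is good.*

(a) *Let $x\in G(K_v)\cap\mathcal O_v$ be a general element that has a model and is not scalar modulo $v$. Then $x\in\Omega_v$.*

(b) *For every $w\in G(K_v)\cap\mathcal O_v$, the coset $wT(K_v)$ meets $\Omega_v$.*

*Proof.* (a) Let $y=g_1hg_2h^{-1}$ be a model, with $h=p+qj$. The norms of $p$ and $q$ are integral, so $p$ and $q$ are integral and $y\in\mathcal O_v$.

Suppose $y$ were scalar modulo $v$. Then $\operatorname{Trd}y\equiv\pm2$. Also $g_2-\bar g_2$ is a unit, because it divides $t_+-t_-$, so (2) would give $pq\equiv0$. By (3), $\operatorname{Trd}y$ would then be congruent to $t_+$ or $t_-$. This is impossible at a good place.

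Thus $x$ and $y$ each have a cyclic vector in $R_v^2$. They have the same characteristic polynomial, so they are conjugate by some $d\in\mathrm{GL}_2(R_v)$. The unit $\operatorname{Nrd}d$ is a norm, and Lemma 3.1(b) applies.

(b) We claim there is a $\tau\in T(K_v)$ such that $\operatorname{Trd}(w\tau)=\operatorname{Tr}(p(w)\tau)$ is not congruent to any of $2,-2,t_+,t_-$. If $p(w)\equiv0$, then any $\tau$ will do. Otherwise, note that $T(K_v)$ maps onto the norm-one group of the residue field of $L_v$, which has more than $8$ elements. On this group the function $\operatorname{Tr}(p(w)\tau)$ takes each value at most twice, so it takes at least five values. This proves the claim.

For such a $\tau$, the element $x=w\tau$ is general and is not scalar modulo $v$. The numbers $s(x)$ and $(s(x)-1)/\beta$ are units, so $x$ has a model. Now apply (a). $\square$

The next proposition is the Hasse principle on which the paper depends.

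**(4.2) Proposition.** *Let $w\in G(K)$. Suppose that $p(w)$ and $q(w)$ are non-zero, and that neither of the two numbers*
$$a\bigl(t_\pm^2-4N(p(w))\bigr) \tag{4}$$
*is a square in $K$. Suppose that for every place $v$ there is a $\tau_v\in T(K_v)$ with $w\tau_v\in\Omega_v$. Then there is a $\tau\in T(K)$, as close as we like to $\tau_v$ for $v\in\Sigma$, with $w\tau\in\Omega$.*

*Proof.* The formula $\tau(u)=(u+i)/(u-i)$ parametrizes the points of $T$ other than $1$. Since $\Omega_v$ is open, we may move each $\tau_v$ slightly and assume that $\tau_v=\tau(u_v)$ with $u_v\in K_v$. Define
$$P_1(u)=(u^2-a)\,s(w\tau(u)),\qquad P_2(u)=(u^2-a)\,\frac{s(w\tau(u))-1}{\beta}.$$
Write $p(w)=\alpha+\gamma i$. For $t\in K$ we have
$$(u^2-a)\bigl(\operatorname{Trd}(w\tau(u))-t\bigr)=(2\alpha-t)u^2+4a\gamma u+a(2\alpha+t),$$
and the right-hand side has discriminant $4a\bigl(t^2-4N(p(w))\bigr)$. So our hypothesis on (4) shows that $P_1$ and $P_2$ are irreducible quadratic polynomials. They are not proportional, because $p(w)\neq0$ implies that $s(w\tau(u))$ is not constant. Hence they are coprime.

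We have $u^2-a=N(u+i)$. So by Lemma 3.1(a), a general element $w\tau(u)$ has a model exactly when $P_1(u)$ and $P_2(u)$ are both norms. In particular, the $u_v$ satisfy the hypothesis of Lemma 2.1.

Let $S$ be a finite set of places, containing $\Sigma$, such that every place outside $S$ is either split, or is good with $w\in\mathcal O_v$ and $q(w)$ a unit. By Lemma 2.1 there is a $u\in K$, close to $u_v$ for $v\in S$, such that $P_1(u)$ and $P_2(u)$ are norms. Let $x=w\tau(u)$.

For $v\in S$ we have $x\in\Omega_v$ because $\Omega_v$ is open. In particular $x$ is general, and so it has a model over $K$. At a split place we have $x\in\Omega_v$ by Lemma 3.2(b). At every remaining place, $x$ lies in $\mathcal O_v$ and $q(x)=q(w)\overline{\tau(u)}$ is a unit, so $x\in\Omega_v$ by Lemma 4.1(a). Proposition 3.3 now gives $x\in\Omega$. $\square$

We can remove the local conditions outside $\Sigma$ at the cost of a few more factors.

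**(4.3) Proposition.** *There is an open neighborhood $U=\prod_{v\in\Sigma}U_v$ of $1$ in $G_\Sigma$ with the following property. For every $z\in G(K)\cap U$ there is a $\tau\in T(K)$, as close as we like to $1$ at the places of $\Sigma$, such that $z\tau\in C^{[10]}$.*

*Proof.* By weak approximation, $N(p(h))$ takes infinitely many values on $G(K)$. So by (3) the set $\Omega$ is not empty. Fix $y_0\in\Omega$ and let $U_v=y_0^{-1}\Omega_v$ for $v\in\Sigma$.

Suppose $z\in G(K)\cap U$. Choose a finite split place $v_1$. On $G(K_{v_1})$ the function $N(p(w))$ takes every value in $K_{v_1}$. Let $W$ be the set of general $w\in G(K_{v_1})$ for which $N(p(w))$ has odd and sufficiently negative valuation. Then $W$ is open and non-empty, and $W\subset\Omega_{v_1}$. For $w\in W$, the elements $p(w)$ and $q(w)$ are invertible and neither of the numbers (4) is a square in $K_{v_1}$.

Let $S$ be a finite set that contains $\Sigma$, $v_1$, and the infinite places, and such that every place outside $S$ is either split, or is good with $y_0z\in\mathcal O_v$. For each $v\in S\setminus\Sigma$, Lemma 3.2(c) gives $h_{1,v},\dots,h_{4,v}\in G(K_v)$ with
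$$b(h_{1,v},\dots,h_{4,v})\,y_0z\in\Omega_v. \tag{5}$$
At $v_1$ we may arrange that this element lies in $W$. For $v\in\Sigma$, statement (5) holds with every $h_{k,v}$ equal to $1$.

Choose a split place $v_0\notin S$. By strong approximation there are $h_1,\dots,h_4\in G(K)$ that are close to the $h_{k,v}$ for $v\in S$ and that lie in $\mathcal O_v$ for every good $v\notin S$. Put
$$b=b(h_1,\dots,h_4)\in C^{[4]},\qquad w=b\,y_0z.$$

We check the hypotheses of Proposition 4.2. The conditions on $p(w)$ and $q(w)$ hold because $w\in W$. For $v\in S$ we can take $\tau_v=1$. Since $w$ is general, we can also take $\tau_v=1$ at every split place, including $v_0$. Every other place is good with $w\in\mathcal O_v$, and there Lemma 4.1(b) provides $\tau_v$.

We obtain a $\tau\in T(K)$, close to $1$ at $\Sigma$, with $w\tau\in\Omega$. Then $z\tau=y_0^{-1}b^{-1}(w\tau)$ is a product of at most $3+4+3$ elements of $C\cup C^{-1}$. $\square$

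## 5. Elements of the torus

We keep the notation of §4. For $x\in G(K)$ with $p(x)\ne0$, define
$$\varphi(x)=p(x)\big/\,\overline{p(x)}\in T(K).$$
The following lemma expresses the familiar fact that a quaternion of trace zero has scalar square.

**(5.1) Lemma.** *If $x\in C^{[n]}$ and $p(x)\neq0$, then $\varphi(x)\in C^{[2n]}$.*

*Proof.* Write $x=p+qj$ and let $\nu=i\bar p$. By (1),
$$x\cdot\nu x\nu^{-1}=(p+qj)\bigl(p-(\bar p/p)qj\bigr)=(p/\bar p)\bigl(N(p)-\beta N(q)\bigr)=\varphi(x).$$
The set $C^{[n]}$ is stable under conjugation by $\nu\in L^*$, so both factors lie in $C^{[n]}$. $\square$

The map $\varphi$ is not a homomorphism. We show that its failure to be one accounts for every element of the torus near the identity.

**(5.2) Proposition.** *Let $U=\prod_{v\in\Sigma}U_v$ be an open neighborhood of $1$ in $G_\Sigma$. If $\tau\in T(K)$ is close enough to $1$ at the places of $\Sigma$, then there are $w_1,w_2\in G(K)\cap U$ such that*
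$$\tau=\varphi(w_1w_2)\,\varphi(w_1)^{-1}\varphi(w_2)^{-1},$$
*all three terms being defined.*

*Proof.* For each $v\in\Sigma$, fix a compact set $B_v\subset U_v$ with non-empty interior on which $p$ and $q$ do not vanish. These sets do not depend on $\tau$. Write $\tau=\mu/\bar\mu$ with $\mu=1+ci$, where $c\in K$ is small at $\Sigma$.

Suppose $w_2=p_2+q_2j\in G(K)$ has been chosen with $p_2q_2\ne0$, and put
$$r=\frac{\beta N(q_2)}{N(p_2)}=1-\frac1{N(p_2)}.$$
We look for $w_1$ in the form
$$w_1=\eta^{-1}\Bigl(1+\frac{(\lambda\mu-1)\,p_2}{\beta\,\bar q_2}\,j\Bigr),\qquad \lambda\in K^*,\ \eta\in L^*. \tag{6}$$
For such a $w_1$ we have
$$p(w_1w_2)=p(w_1)p_2+\beta\,q(w_1)\bar q_2=\lambda\mu\,p(w_1)p_2,$$
which gives the formula for $\tau$. The condition $\operatorname{Nrd}w_1=1$ is the equation
$$N(\eta)=1-\frac{N(\lambda\mu-1)}{r}. \tag{7}$$

Equation (7) defines a quadric surface in the variables $(\lambda,\eta)$. The binary form $N(\lambda\mu-\kappa)-r\kappa^2$ has determinant $N(\mu)/N(p_2)-1$, so the projective closure of the surface is smooth if $N(p_2)\neq N(\mu)$. We now find local solutions of (7), in three cases.

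First suppose $v\in\Sigma$ and $w_2\in B_v$. Take $\lambda=1$, and let $\eta\in K_v$ be the square root of $1+ac^2/r$ that is near $1$. As $c$ tends to $0$, this solution exists and the element (6) tends to $1$, uniformly for $w_2\in B_v$. So if $c$ is small enough, then $w_1\in U_v$ for every $w_2\in B_v$. This is the only condition we place on $\tau$.

Next suppose $v\notin\Sigma$ and $-\beta$ is a norm at $v$. Take $\lambda=0$. The right-hand side of (7) is then $-1/(\beta N(q_2))$, which is a norm, so there is a local solution.

Only finitely many places remain, and $D$ is split at each of them. At such a place take $\lambda=2\varepsilon^2$, where $\varepsilon\neq0$ is so small that
$$1-N(\lambda\mu-1)=4\varepsilon^2\bigl(1-\varepsilon^2N(\mu)\bigr)$$
is a non-zero square. The right-hand side of (7) is then also a non-zero square if $r$ is close enough to $1$, that is, if $N(p_2)$ is large enough at $v$. By §2, this is a non-empty open condition on $w_2\in G(K_v)$.

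By weak approximation we can choose $w_2\in G(K)$ that satisfies the conditions of the first and third cases and has $N(p_2)\neq N(\mu)$. The smooth quadric (7) then has points everywhere locally. It therefore has a rational point as close as we like to the chosen solutions at $\Sigma$. For such a point $\lambda$ and $\eta$ are non-zero, and $w_1\in G(K)\cap U$. $\square$

We can now prove the main theorem.

**(1.3) Theorem.** *Let $C$ be the conjugacy class in $G(K)$ of an element $g\ne\pm1$. There is an open neighborhood $U$ of $1$ in $G_\Sigma$ such that $G(K)\cap U\subset C^{[180]}$. If $g$ has infinite order, then $180$ may be replaced by $90$.*

*Proof.* In the first two steps we assume that $g$ has infinite order, and we take $U$ from Proposition 4.3.

*Step one.* We show that every $\tau\in T(K)$ that is close enough to $1$ at $\Sigma$ lies in $C^{[80]}$. Choose $w_1$ and $w_2$ as in Proposition 5.2. By Proposition 4.3 there are $\tau_1,\tau_2\in T(K)$ with $w_k\tau_k\in C^{[10]}$. Since $\tau_1w_1$ is conjugate to $w_1\tau_1$, the elements $x_1=\tau_1w_1$ and $x_2=w_2\tau_2$ both lie in $C^{[10]}$.

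Multiplying $x$ on either side by an element $\sigma\in T(K)$ multiplies $\varphi(x)$ by $\sigma^2$. Hence
$$\tau=\varphi(x_1x_2)\,\varphi(x_1)^{-1}\varphi(x_2)^{-1}.$$
By Lemma 5.1, the three factors lie in $C^{[40]}$, $C^{[20]}$, and $C^{[20]}$.

*Step two.* Suppose $z\in G(K)\cap U$. By Proposition 4.3 we have $z\tau\in C^{[10]}$ for some $\tau$ to which step one applies. Therefore $z\in C^{[90]}$.

*Step three.* Suppose $g$ has finite order. By (3) and weak approximation, the commutators $ghg^{-1}h^{-1}$ with $h\in G(K)$ have infinitely many different traces. The elements of finite order in $G(K)$ have only finitely many traces, because their eigenvalues are roots of unity of bounded degree. So $C^{[2]}$ contains an element $g'$ of infinite order, together with its whole conjugacy class. The theorem follows by applying step two to $g'$. $\square$

## 6. Width

In this section we deduce the remaining theorems of the introduction.

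*Proof of Theorem 1.1.* Let $C$ and $U$ be as in Theorem 1.3. Write
$$z=\prod_{k=1}^n h_kg^{e_k}h_k^{-1}\qquad\text{with } h_k\in G_\Sigma,\ e_k=\pm1.$$
Replace each $h_k$ by a nearby element of $G(K)$. This gives an $x\in C^{[n]}$ with $x^{-1}z\in U$. Then $x^{-1}z\in C^{[180]}$, so $z\in C^{[n+180]}$. $\square$

*Proof of Theorem 1.2.* Let $H$ be a subgroup of $G(K)$ and let $U$ be an open neighborhood of $1$ in $G_\Sigma$. The closure of $H$ is compact and is covered by the open sets $hU$ with $h\in H$. So there are $h_1,\dots,h_m\in H$ with
$$H\subset\bigcup_{k=1}^m h_k\,(G(K)\cap U). \tag{8}$$

Let $X$ be any subset of $G(K)$ that is stable under conjugation, such as a conjugacy class or the set of values of a word. If $X\subset\{\pm1\}$, then its width is clearly finite. Otherwise Theorem 1.3 gives a $U$ with $G(K)\cap U\subset X^{[180]}$. Applying (8) to the subgroup generated by $X$ shows that $X$ has finite width.

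A bi-invariant metric is bounded on $C^{[180]}$ for any conjugacy class $C$. Theorem 1.3 and (8), with $H=G(K)$, show that it is bounded on $G(K)$.

Finally, let $X$ be the class in $D^*/K^*$ of an element $\gamma\in D^*\setminus K^*$, and let $H'$ be the subgroup it generates. The group $G$ is connected and $G(K)$ is Zariski dense in it, so some commutator $\gamma h\gamma^{-1}h^{-1}$ with $h\in G(K)$ is different from $\pm1$. By Theorem 1.3, the set $X^{[360]}$ contains the image of $G(K)\cap U$ for some $U$.

Let $H$ be the inverse image of $H'$ in $G(K)$. The reduced norm maps $H'$ onto a subgroup of $K^*/K^{*2}$ of order at most two, and the kernel is the image of $H$. So by (8), the group $H'$ is covered by finitely many translates of $X^{[360]}$ by elements of $H'$. Thus $X$ has finite width. $\square$

When $D$ ramifies only at real places the local problem is elementary, and the bounds become explicit.

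**(6.1) Corollary.** *Suppose every place in $\Sigma$ is real.*

(a) *Let $g\in G(K)$ be different from $\pm1$. For $v\in\Sigma$ write $|\operatorname{Trd}g|_v=2\cos\theta_v$ with $0<\theta_v\le\pi/2$, and let $\theta$ be the least of the $\theta_v$. Then the class of $g$ generates $G(K)$, and its width lies between $\pi/(2\theta)$ and $\pi/\theta+181$.*

(b) *For every $m\geq1$, every element of $G(K)$ is a product of $91$ $m$th powers.*

*Proof.* For $v\in\Sigma$ the group $G(K_v)$ is the unit $3$-sphere. Up to sign, the class of $g$ in it is the sphere of radius $\theta_v$ about $1$. By induction, for $n\geq2$ the products of exactly $n$ conjugates of $g$ form, up to sign, the closed ball of radius $\min(n\theta_v,\pi)$ about $1$.

So $\lceil\pi/\theta\rceil$ conjugates suffice to cover $G_\Sigma$, and Theorem 1.1 gives the upper bound in (a). For the lower bound, take $v$ with $\theta_v=\theta$. A product of at most $n$ conjugates of $g^{\pm1}$ lies within $n\theta$ of $1$ or $-1$ at this place. Since $G(K)$ is dense, such products can cover $G(K)$ only if $n\theta\geq\pi/2$.

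For (b), let $g$ be the $m$th power of an element of infinite order, and take $U$ from Theorem 1.3. Any $z\in G(K)$ has an $m$th root in $G_\Sigma$, so there is an $x\in G(K)$ with $x^{-m}z\in U$. This element is a product of at most $90$ conjugates of $g^{\pm1}$, and each of them is an $m$th power. $\square$

Part (a) shows that the widths in Theorem 1.2 cannot be bounded independently of the conjugacy class, so the local term in Theorem 1.1 is necessary.
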